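\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,bbm,mathrsfs,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cU}{\mathscr{U}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cl}{cl}

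\begin{document}

\title{Two-sided ideals of Kac--Moody $2$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all $2$-ideals of Kac--Moody $2$-categories of finite type, and of affine type at non-zero level. In types $ADE$ and characteristic zero their lattice is the lattice of $\mathfrak{g}[t^{-1}]$-submodules of a level one module over the affine Lie algebra. In every symmetrizable type we show that a $2$-representation with a central character is faithful, modulo that character, as soon as none of its weight categories is zero. In finite type, and in affine type at non-zero level, we also determine the annihilators of all simple $2$-representations.
\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

The simple modules over a large algebra can seldom be listed, but their annihilators often can. The model is Duflo's theorem on primitive ideals of enveloping algebras. Mazorchuk and Miemietz began the corresponding theory for $2$-categories in \cite{MM1}. They attached a $2$-ideal to each two-sided cell of a fiat $2$-category and proved that it is the annihilator of the cell $2$-representations. Two of their examples, the $\mathfrak{sl}_2$-categorifications and the $2$-Schur algebras, are finitary relatives of the Kac--Moody $2$-category $\cU$ of Khovanov--Lauda \cite{KL} and Rouquier \cite{Ro1}. Simple transitive $2$-representations of finitary quotients of $\cU$ were later classified in \cite{MM2}.

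The present paper determines the $2$-ideals of $\cU$ itself. In other words, it answers the question of which further relations can be imposed on a categorified quantum group. No finiteness, integrability or homogeneity is assumed of $2$-ideals or of $2$-representations. We work with one coset $X$ of the root lattice at a time, as $\cU$ is the disjoint union of these blocks. An endomorphism of an identity $1$-morphism $\one_\lambda$ will be called a \emph{bubble}. Our main result is the following.

\begin{theorem}\label{main}
Let $\g$ be a symmetrizable Kac--Moody algebra with connected Dynkin diagram, and let the ground field be as in Subsection~\ref{s2.1}.
\begin{enumerate}[(a)]
\item\label{main.a} In the reduction of $\cU$ at any central character, every non-zero $2$-ideal contains the identity of some $\one_\lambda$, and the quotient is integrable.
\item\label{main.b} Let $\g$ be of finite type, or affine with $X$ of non-zero level. Then every $2$-ideal of $\cU$ is generated by bubbles. The lattice of $2$-ideals is isomorphic to the lattice of submodules of $\bigoplus_{\lambda\in X}\End(\one_\lambda)$ under multiplication and the explicit operators \eqref{circle}.
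\item\label{main.c} In types $ADE$ and characteristic zero, this is the lattice of $\g[t^{-1}]$-submodules of the irreducible level one $\hat{\g}$-module associated with $X$.
\item\label{main.d} Let $\g$ be of finite type, or affine with $X$ of positive level. Then the annihilators of simple $2$-representations are exactly the prime $2$-ideals. They are indexed by
\[
\Spec Z\ \sqcup\bigsqcup_{\kappa\in X\text{ dominant}}\Spec Z_\kappa,
\]
where $Z$ is the center of $\cU$ and $\Spec Z_\kappa$ is the affine space of tuples of monic polynomials of degrees $\langle\kappa,\alpha_i^\vee\rangle$.
\end{enumerate}
\end{theorem}

Negative level in \eqref{main.d} is obtained by exchanging $\E_i$ and $\F_i$. In finite type and characteristic zero the center is the ground field. Every proper quotient of $\cU$ then has only finitely many non-zero objects, so every $2$-representation with infinitely many non-zero weight categories is faithful. This is in contrast with $U(\g)$, which has many primitive ideals of infinite codimension.

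Faithfulness was previously established for particular families of $2$-representations, mostly in order to prove that $\cU$ is non-degenerate \cite{La,KL,We2}; see also \cite{BL,Ve} for $\mathfrak{sl}_2$. We use Webster's non-degeneracy theorem as an input. One-sided tensor ideals in rigid categories were related to subfunctors of $\Hom(\one,{}_-)$ by Coulembier \cite{Co}, and prime Serre ideals of abelian $2$-categories were studied by Vashaw and Yakimov \cite{VY}. The action of the trace of $\cU$ on centers, and its relation to current algebras, are due to Beliakova, Habiro, Lauda and Webster \cite{BHLW1} and to Shan, Varagnolo and Vasserot \cite{SVV}. Our Lemma~\ref{closure} follows their methods. The use of generating series for bubbles follows \cite{BSW}. We are not aware of an earlier classification of the $2$-ideals of $\cU$, even for $\mathfrak{sl}_2$.

The paper is arranged as follows. Section~\ref{s2} lists the known facts that we need. Section~\ref{s3} determines which bubbles lie in the $2$-ideal generated by given bubbles. Claim~\eqref{main.a} is proved in Section~\ref{s4}, claims~\eqref{main.b} and \eqref{main.c} in Section~\ref{s5}, and claim~\eqref{main.d} in Section~\ref{s6}, where we also describe inclusions between annihilators. Section~\ref{s7} contains examples. In particular, the ascending chain condition holds for intersections of prime $2$-ideals of categorified $\mathfrak{sl}_2$, but fails for arbitrary $2$-ideals.

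\section{Kac--Moody $2$-categories and their $2$-ideals}\label{s2}

\subsection{Notation}\label{s2.1}

Let $C=(a_{ij})_{i,j\in I}$, with $I$ finite, be an indecomposable symmetrizable generalized Cartan matrix. Let $d_i$ be the coprime positive integers with $d_ia_{ij}=d_ja_{ji}$. The ground field $\Bbbk$ is algebraically closed, and its characteristic divides no $d_i$. The latter condition is empty for symmetric $C$ and is needed only for (U3) below.

Let $\g$ be the Kac--Moody algebra of $C$, with linearly independent simple roots $\alpha_i$ and Weyl group $W$. Fix a coset $X$ of the root lattice in the weight lattice and write $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$, so that $(\alpha_j)_i=a_{ij}$. Up to an additive constant, the squared length is a $W$-invariant function $q:X\to\mathbb{Z}$ satisfying
\begin{equation}\label{q}
q(\lambda\pm\alpha_i)-q(\lambda)=2d_i(1\pm\lambda_i).
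\end{equation}
Let $X^\circ\subset X$ consist of the weights that are $W$-conjugate to a dominant or to an antidominant weight. We have $X^\circ=X$ in finite type, and in affine type at non-zero level.

For $i\neq j$ fix polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$, homogeneous of degree $-2d_ia_{ij}$ for $\deg u=2d_i$ and $\deg v=2d_j$, with $t_{ij}:=Q_{ij}(1,0)\neq0$. Put
\[
S_{ii}(u,x)=(u-x)^{-2},\qquad S_{ij}(u,x)=t_{ij}^{-1}Q_{ij}(u,x)\ \ (i\neq j),\qquad \bar S_{ij}=u^{a_{ij}}S_{ij}.
\]
Then $\bar S_{ij}\in 1+xu^{-1}\Bbbk[x][[u^{-1}]]$. The symbol $\Res$ denotes the coefficient of $(x_1\cdots x_n)^{-1}$ in a Laurent series in $x_1^{-1},\dots,x_n^{-1}$.

Let $\cU$ be the Kac--Moody $2$-category for these data, in the cyclic form of \cite{BHLW2}; see \cite{Br} for the comparison of definitions. Its objects are the elements of $X$. Its $1$-morphisms are direct sums of \emph{words} in $\E_i\one_\lambda:\lambda\to\lambda+\alpha_i$ and $\F_i\one_\lambda:\lambda\to\lambda-\alpha_i$. We allow $2$-morphisms of all degrees and use no grading shifts. Passing to the idempotent completion would not change the lattice of $2$-ideals. Horizontal composition is written $\circ_0$. A $2$-morphism between $1$-morphisms $\lambda\to\mu$ is said to \emph{start at} $\lambda$, which is the label of its rightmost region. We abbreviate $\id_{\one_\lambda}$ to $\id_\lambda$.

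\subsection{Known facts}\label{s2.2}

\textbf{(U1)} \cite{BHLW2}. Every word $\G$ has a biadjoint $\G^*$, and diagrams are invariant under isotopy. Hence bending strands does not change the $2$-ideal generated by a $2$-morphism.

\textbf{(U2)} \cite{KL,Ro1}. We have $\E_i\F_j\cong\F_j\E_i$ for $i\neq j$, while $\E_i\F_i\one_\lambda$ and $\F_i\E_i\one_\lambda$ differ by $|\lambda_i|$ summands $\one_\lambda$. Hence every word is a retract of a direct sum of words $\F_{\bi}\E_{\bj}$ of no greater length, where $\bi$ and $\bj$ are sequences in $I$. The same holds for words $\E_{\bj}\F_{\bi}$.

\textbf{(U3)} \cite[Theorem~A]{We2}. The algebra $A_\lambda=\End(\one_\lambda)$ is a polynomial algebra on generators $o_{i,r}$ of degree $2d_ir$, for $i\in I$ and $r\geq1$. A space of $2$-morphisms between words starting at $\lambda$ is a free $A_\lambda$-module. A basis is obtained by choosing one diagram with the minimal number of crossings for each matching of the boundary points, and placing any number of dots at a fixed point of each strand. In particular, such a space is finite dimensional in degrees $\leq D$, for every $D$. Moreover,
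\[
\bigoplus_{\bi,\bj}\Hom(\F_{\bi}\one_\lambda,\F_{\bj}\one_\lambda)=R(\beta)\otimes A_\lambda,
\]
where $\bi$ and $\bj$ have content $\beta$ and $R(\beta)$ is the KLR algebra.

We identify each $A_\lambda$ with $A=\Bbbk[o_{i,r}]$ and put
\[
\bar O_i(u)=1+\sum_{r\geq1}o_{i,r}u^{-r},\qquad O_i^\lambda(u)=u^{\lambda_i}\bar O_i(u).
\]
For $j\in I$ and $n\geq1$ define algebra homomorphisms
\[
\psi_j^\pm:A\to A[x_1,\dots,x_n]^{S_n},\qquad \bar O_i(u)\mapsto\bar O_i(u)\prod_{a=1}^n\bar S_{ij}(u,x_a)^{\pm1}.
\]

\textbf{(U4)} \cite{BHLW2,We1,We2}. The generators can be chosen so that the following holds. Up to non-zero scalars independent of $k$, the circles with $k$ dots that factor through $\F_i\E_i\one_\lambda$ and $\E_i\F_i\one_\lambda$ equal $\Res x^kO_i^\lambda(x)$ and $\Res x^kO_i^\lambda(x)^{-1}$, respectively. A bubble $f$ placed to the left of $\F_j^n\one_\lambda$ equals $\psi_j^+(f)$, with coefficients placed to the right and with $x_1,\dots,x_n$ read as dots. For $\E_j^n\one_\lambda$ the same is true with $\psi_j^-$.

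For dominant $\kappa$ put $Z_\kappa=A_\kappa/(o_{i,r}:r>\kappa_i)$. A homomorphism $\pi$ from $Z_\kappa$ to a field $K$ is the same as a tuple of monic polynomials $\pi_i=\pi(O_i^\kappa)\in K[u]$ of degrees $\kappa_i$.

\textbf{(U5)} \cite{KK,Ro2,We1}. The finitely generated projective modules over the cyclotomic KLR algebras defined by $\pi$ form a $2$-representation $\mathbf{M}(\pi)$. Its morphism spaces are finite dimensional over $K$. It has an object $v$ of weight $\kappa$ with $\End(v)=K$, on which $A_\kappa$ acts by $\pi$. Every object is a retract of a direct sum of objects $\F_{\bi}v$. If $\pi_i=u^{\kappa_i}$ for all $i$, then $\mathbf{M}(\pi)(\mu)\neq0$ exactly when $\mu$ is a weight of the irreducible $\g$-module of highest weight $\kappa$.

\subsection{$2$-ideals}\label{s2.3}

As in \cite{MM1}, a \emph{$2$-ideal} is a family of subspaces of $2$-morphisms that is closed under both compositions with arbitrary $2$-morphisms. We write $\langle N\rangle$ for the $2$-ideal generated by a set $N$. The product $\cI\cJ$ is generated by all $\alpha\circ_0\beta$ with $\alpha\in\cI$ and $\beta\in\cJ$. A proper $2$-ideal $\cP$ is \emph{prime} if $\cI\cJ\subset\cP$ implies $\cI\subset\cP$ or $\cJ\subset\cP$. The \emph{support} of $\cI$ is
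\[
\supp\cI=\{\lambda\in X:\id_\lambda\notin\cI\}.
\]

A \emph{$2$-representation} is a linear $2$-functor to additive $\Bbbk$-linear categories. It is \emph{faithful} if its annihilator is zero. It is \emph{simple} if it is non-zero and has no non-zero proper $\cU$-stable ideal of morphisms.

\section{The Fock space of bubbles}\label{s3}

\subsection{Circle operators}\label{s3.1}

Put $V=\bigoplus_{\lambda\in X}A_\lambda$ and $\Delta=\prod_{a<b}(x_a-x_b)$. For $j\in I$, $n\geq1$ and $p\in\Bbbk[x_1,\dots,x_n]$ define the \emph{circle operators}
\begin{equation}\label{circle}
C^\pm_{j,p}:A_{\lambda\mp n\alpha_j}\to A_\lambda,\qquad
f\mapsto\Res\Big(p\,\Delta\,\psi_j^\pm(f)\prod_{a=1}^nO_j^\lambda(x_a)^{\mp1}\Big).
\end{equation}
A \emph{submodule} of $V$ is a subspace $\bigoplus_\lambda N_\lambda$ that is stable under all circle operators and in which each $N_\lambda$ is an ideal of $A_\lambda$.

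Define the \emph{energy} of a homogeneous $f\in A_\lambda$ as $\deg f+q(\lambda)$. By \eqref{q}, if $p$ is a monomial of ordinary degree $e$, then $C^\pm_{j,p}$ changes the energy by $2d_j\big(e-\binom n2\big)$. If $e<\binom n2$, then two exponents of $p$ coincide and the operator is zero. Therefore
\begin{equation}\label{energy}
\text{the elements of energy at least $N$ span a submodule of $V$.}
\end{equation}

\subsection{Closed diagrams}\label{s3.2}

Let $\G:\lambda\to\mu$ be a word, $\gamma\in\End(\G)$ and $f\in A_\mu$. Closing the strands of $\gamma$ to the left, around $f$, gives a bubble $\cl(\gamma,f)\in A_\lambda$. By (U1) we have $\cl(\gamma\gamma',f)=\cl(\gamma'\gamma,f)$. The closure of a horizontal composite is the composite of the closures. We write $\tau_w$ for the KLR diagram of a reduced expression of $w\in S_n$, and $w_0$ for the longest element.

\begin{lemma}\label{closure}
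\begin{enumerate}[(i)]
\item\label{cl.1} Up to a non-zero scalar, $\cl(\tau_{w_0}p,{}_-)$ equals $C^+_{j,p}$ for $\G=\F_j^n\one_\lambda$, and $C^-_{j,p}$ for $\G=\E_j^n\one_\lambda$.
\item\label{cl.2} Every operator $\cl(\gamma,{}_-)$ is a linear combination of composites of circle operators and multiplications by bubbles. In characteristic zero, the circle operators with $n=1$ suffice.
\end{enumerate}
\end{lemma}

\begin{proof}
The nil-Hecke algebra $R(n\alpha_j)$ is the algebra of $n!\times n!$ matrices over the symmetric polynomials. The matrix trace of $\tau_{w_0}p$ is $\pm\partial p$, where $\partial p=\Delta^{-1}\sum_w\mathrm{sgn}(w)\,w(p)$. As $\partial$ maps onto the symmetric polynomials, the elements $\tau_{w_0}p$ span the nil-Hecke algebra modulo commutators. In characteristic zero, $\tau_{w_0}p$ is congruent to $\pm\partial p/n!$.

Claim~\eqref{cl.1} is the formula for thick bubbles from \cite{KLMS}; we recall why it holds for $\F_j^n$, the other case being symmetric. Sliding $f$ outwards reduces it to $f=1$. It is then an identity in categorified $\mathfrak{sl}_2$ over $\mathbb{Z}$, whose bubble algebra is torsion free \cite{La}, so we may work over $\mathbb{Q}$. By (U4), closing a polynomial $s$ one strand at a time gives $\Res\big(s\Delta^2\prod_aO_j^\lambda(x_a)^{-1}\big)$. Now take $s=\partial p/n!$.

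We prove claim~\eqref{cl.2} by induction on the length of $\G$. By (U2) and cyclicity we may assume that $\G=\F_{\bi}\E_{\bj}\one_\lambda$, and by (U3) that $\gamma$ is a basis diagram. If $\gamma$ has a cap, it can be drawn so that it factors through a shorter word, and induction applies. Otherwise it is a horizontal composite of two KLR diagrams. It thus suffices to show that, modulo commutators, $R(\beta)$ is spanned by horizontal composites of diagrams of one color each.

Consider $p\tau_w$ on a given sequence of colors, with $p$ a monomial, and use induction on the number of crossings. Let $s$ be a simple reflection with $sws\neq w$ and $\ell(sws)\leq\ell(w)$. Then $w$ has a reduced expression that begins or ends with $s$. Move this crossing to the other end. Modulo diagrams with fewer crossings, the result is zero or has the form $p'\tau_{sws}$. By \cite[Theorem~3.2.9]{GP}, such steps lead to an element $w$ of minimal length in its conjugacy class, that is, to a product of cycles supported on disjoint intervals. If $w$ changes the sequence of colors, then the diagram is a commutator. Otherwise each interval has one color, as required.

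In characteristic zero each factor can be replaced by a polynomial, whose closure involves only operators with $n=1$.
\end{proof}

For a $2$-ideal $\cI$ put $V(\cI)=\bigoplus_\lambda(\cI\cap A_\lambda)$.

\begin{proposition}\label{galois}
The space $V(\cI)$ is a submodule of $V$. For every submodule $N$ of $V$ we have $V(\langle N\rangle)=N$.
\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{closure}\eqref{cl.1}. The space $\langle N\rangle\cap A_\lambda$ is spanned by composites
\[
\one_\lambda\longrightarrow\rH\,\one_\mu\,\G\xrightarrow{\ \id\circ_0f\circ_0\id\ }\rH\,\one_\mu\,\G\longrightarrow\one_\lambda,\qquad f\in N_\mu.
\]
By adjunction the outer maps correspond to maps $\rH^*\to\G$ and $\G\to\rH^*$. The composite equals $\cl(\gamma,f)$, where $\gamma\in\End(\rH^*)$ is their product. It lies in $N$ by Lemma~\ref{closure}\eqref{cl.2}.
\end{proof}

\subsection{Supports}\label{s3.3}

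\begin{lemma}\label{strings}
\begin{enumerate}[(i)]
\item\label{st.1} The $1$-morphism $\one_\lambda$ is a retract of $\E_j^n\F_j^n\one_\lambda$ if $0\leq n\leq\lambda_j$, and of $\F_j^n\E_j^n\one_\lambda$ if $0\leq n\leq-\lambda_j$.
\item\label{st.2} If $\lambda\in\supp\cI$, then $\supp\cI$ contains the $\alpha_j$-string from $\lambda$ to $s_j\lambda$. In particular, $\supp\cI$ is $W$-stable.
\item\label{st.3} If $\supp\cI\neq X$, then $\supp\cI$ meets every line $\lambda+\mathbb{Z}\alpha_i$ in a finite set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1\leq n\leq\pm\lambda_j$ and $p=\prod_ax_a^{|\lambda_j|-a}$. Then $C^\pm_{j,p}(1)$ is a coefficient of $\Delta$ equal to $1$ or $-1$. This proves \eqref{st.1}, and \eqref{st.2} follows.

By \eqref{st.2}, a line that meets $\supp\cI$ in an infinite set is contained in it. Suppose that this happens. Choose a maximal, necessarily non-empty, $J\subset I$ such that $\supp\cI$ contains a coset of $\sum_{i\in J}\mathbb{Z}\alpha_i$. If $J\neq I$, take neighbors $i\in J$ and $j\notin J$. Let $\nu$ lie in the coset and let $m\in\mathbb{Z}$. By \eqref{st.2}, the weight $\nu+n\alpha_i+m\alpha_j$ lies in $\supp\cI$ for infinitely many $n$, and hence for all $n$. This contradicts maximality. So $J=I$ and $\supp\cI=X$.
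\end{proof}

\section{The center and faithful $2$-representations}\label{s4}

\subsection{The center}\label{s4.1}

The \emph{center} $Z$ of $\cU$ consists of the families of bubbles $(z_\lambda)_{\lambda\in X}$ that slide through all strands. Setting the dot to zero in (U4) shows that all $z_\lambda$ are the same element of $A$. Hence
\[
Z=\{f\in A:\psi_j^+(f)=f\text{ for all }j\}.
\]

Make $A$ a connected graded Hopf algebra by declaring the series $\bar O_i(u)$ group-like. Let $\Lambda$ be the Hopf algebra of functions that are symmetric in each of the infinite alphabets $x_{j,1},x_{j,2},\dots$, for $j\in I$, where $\deg x_{j,a}=2d_j$. The assignment $\bar O_i(u)\mapsto\prod_{j,a}\bar S_{ij}(u,x_{j,a})$ defines a graded Hopf algebra homomorphism $\varphi:A\to\Lambda$. Let $B$ be its image, and let $\rho:A\to A\otimes B$ be the induced coaction. The maps $\psi_j^+$ are specializations of $\rho$, and $Z$ is the algebra of coinvariants. By \cite[Theorem~4.7]{MiMo},
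\begin{equation}\label{free}
A\cong Z\otimes B\quad\text{as graded $Z$-modules and $B$-comodules.}
\end{equation}

\begin{lemma}\label{center}
Let $C$ be of finite type. Then $Z=\Bbbk$ if and only if $\det C$ and the determinant of the Cartan matrix of the short simple roots are non-zero in $\Bbbk$. In particular, $Z=\Bbbk$ in characteristic zero.
\end{lemma}

\begin{proof}
By \eqref{free}, $Z=\Bbbk$ if and only if $\varphi$ is injective. Injectivity can be tested on primitive elements. In degree $2m$, the primitive elements of both $A$ and $\Lambda$ have bases of power sums indexed by $I_m=\{i:d_i\mid m\}$. In these bases $-\varphi$ has a matrix $(c_{ij})$ with $c_{ii}=2$, where $-c_{ij}$, for $i\neq j$, is the sum of the $(m/d_i)$-th powers of the roots of $Q_{ij}(u,1)$. For neighbors $i,j$ the polynomial $Q_{ij}$ has two terms, and one reads off that $c_{ij}c_{ji}=a_{ij}a_{ji}$. As the Dynkin diagram is a tree, $\det(c_{ij})=\det(a_{ij})_{i,j\in I_m}$.
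\end{proof}

\subsection{Central reductions}\label{s4.2}

Let $K$ be a commutative $Z$-algebra that is an integral domain. Put $\cU_K=K\otimes_Z\cU$ and $A_K=K\otimes_ZA$. If $K$ is a field, then $\cU_K$ is the \emph{reduction of $\cU$ at the central character} $Z\to K$. The results of Section~\ref{s3} on closures and supports hold in $\cU_K$ as well. For $0\neq f\in A_K$ let $|f|$ be the largest $m$ for which $\rho(f)$ has a non-zero component in $A_K\otimes B_m$.

\begin{lemma}\label{domain}
\begin{enumerate}[(i)]
\item\label{do.1} The algebra $A_K$ is an integral domain containing $K$. If $\psi_j^+(f)=f$ in one variable for all $j$, then $f\in K$.
\item\label{do.2} If $c\neq0$ is the coefficient in $\psi_j^+(f)$ of a monomial of ordinary degree $M$, then $0\leq|c|\leq|f|-2d_jM$.
\item\label{do.3} The series $\bar O_i(u)$ is not a rational function over any field containing $A_K$.
\end{enumerate}
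\end{lemma}

\begin{proof}
By \eqref{free} we have $A_K\cong K\otimes B$ as comodules. So the coinvariants are $K$, and the top component of $\rho(f)$ is a non-zero element of $K\otimes B\subset A_K\otimes B$. The algebra $K\otimes B$ is a subring of the integral domain $K\otimes\Lambda$, and $\rho$ is multiplicative. This proves \eqref{do.1}. Claim~\eqref{do.2} follows from coassociativity.

By Kronecker's theorem, a series in $u^{-1}$ is rational if and only if its Hankel matrix has finite rank, and this rank is the number of poles counted with multiplicity. Suppose that the rank for $\bar O_i(u)$ is $N$. Apply $\psi_i^+$, with $n=N+1$, to the vanishing minors. It follows that $\bar O_i(u)\prod_a(1-x_a/u)^{-2}$ has at most $N$ poles over $\Frac(A_K)(x_1,\dots,x_n)$. But each $x_a$ is a pole. This proves \eqref{do.3}.
\end{proof}

\begin{proposition}\label{detect}
A non-zero $2$-ideal $\cI$ of $\cU_K$ contains a non-zero bubble in every weight.
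\end{proposition}

\begin{proof}
By (U1) and (U2), $\cI$ contains a non-zero $2$-morphism $\one_\nu\to\E_{\bj}\F_{\bi}\one_\nu$. Bending it, we see that $\cI$ meets some algebra $R(\beta)\otimes A_K$ in a non-zero ideal.

Let $n$ be the height of $\beta$, and let $P\subset R(\beta)$ be the central polynomial algebra of symmetric elements. Then $R(\beta)$ is free of rank $(n!)^2$ over $P$, and it acts faithfully on its polynomial representation, which is free of rank $n!$ (see \cite{Ro1}). Hence $R(\beta)\otimes A_K$ embeds in its localization over $\Frac(P\otimes A_K)$, and this localization is a matrix algebra. So our ideal contains a non-zero element of $P\otimes A_K$. In particular, $\cI$ contains a non-zero polynomial $z\in A_K[x_1,\dots,x_n]$ in the dots on some word $\F_{\bi}\one_\nu$.

Let the leftmost strand have color $j$ and dot $x_n$. Add $k$ dots to it and close it to the left. By (U4) the result is a non-zero multiple of
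\[
\Res_{x_n}\big(x_n^k\,z\,T\,O_j^\nu(x_n)^{-1}\big),
\]
where $T$ is a non-zero rational function of $x_1,\dots,x_n$, independent of $k$. If this vanished for all $k\geq0$, then $zT\,O_j^\nu(x_n)^{-1}$ would be a polynomial in $x_n$, contrary to Lemma~\ref{domain}\eqref{do.3}. So $\cI$ contains a non-zero polynomial on $n-1$ strands. By induction it contains a non-zero bubble.

For the same reason, if $f$ is a non-zero bubble, then for each $j$ and each sign there is $k$ with $C^\pm_{j,x^k}(f)\neq0$. In this way we reach every weight of $X$.
\end{proof}

\subsection{Non-zero $2$-ideals contain identities}\label{s4.3}

\begin{theorem}\label{identity}
Every non-zero $2$-ideal $\cI$ of $\cU_K$ contains $z\,\id_\mu$ for some $\mu\in X$ and some non-zero $z\in K$.
\end{theorem}

\begin{proof}
By Proposition~\ref{detect}, $\cI$ contains non-zero bubbles. Among all of them, in all weights, choose $f$ with $|f|$ minimal, and let $\mu$ be its weight. Suppose that $f\notin K$. By Lemma~\ref{domain}\eqref{do.1} there is $j$ with $\psi_j^+(f)\neq f$ in one variable.

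Choose $n\geq1$ with $\mu_j+n\geq|f|$, and put $\lambda=\mu+n\alpha_j$. Let $M$ be the total degree of $g=\psi_j^+(f)\in A_K[x_1,\dots,x_n]$, and let $g_M$ be its homogeneous part of degree $M$. We have $M\geq1$ by the choice of $j$, and $M\leq|f|$ by Lemma~\ref{domain}\eqref{do.2}. Choose a monomial $x_1^{m_1}\cdots x_n^{m_n}$ that has a non-zero coefficient $c$ in $\Delta g_M$. Then
\[
m_a\leq M+n-1\leq\mu_j+2n-1=\lambda_j-1,
\]
so $p=\prod_ax_a^{\lambda_j-1-m_a}$ is a polynomial.

By \eqref{circle}, $C^+_{j,p}(f)$ is the coefficient of the chosen monomial in $\Delta g\prod_a\bar O_j(x_a)^{-1}$. The part of this series of highest total degree is $\Delta g_M$. Therefore $c=C^+_{j,p}(f)\in\cI$. But $c$ is a linear combination of coefficients of $g_M$, so $|c|<|f|$ by Lemma~\ref{domain}\eqref{do.2}. This contradicts the choice of $f$.
\end{proof}

Together with Lemma~\ref{strings}\eqref{st.3}, this gives Theorem~\ref{main}\eqref{main.a}, which we restate as follows.

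\begin{corollary}\label{faithful}
Let $K$ be a field. A $2$-representation $\mathbf{M}$ of $\cU_K$ is faithful if and only if $\mathbf{M}(\lambda)\neq0$ for all $\lambda\in X$. If $\mathbf{M}$ is not faithful, then, for all $\lambda$ and $i$, both $\E_i^n\one_\lambda$ and $\F_i^n\one_\lambda$ act as zero for large $n$.
\end{corollary}

\section{Classification of $2$-ideals}\label{s5}

\subsection{Generation by bubbles}\label{s5.1}

Put
\[
\cJ^\circ=\langle\id_\mu:\mu\notin X^\circ\rangle,\qquad\cJ_N=\langle\id_\mu:q(\mu)\geq N\rangle.
\]
These $2$-ideals are graded. In finite type, and in affine type at non-zero level, we have $\cJ^\circ=0$. The next theorem therefore contains Theorem~\ref{main}\eqref{main.b}.

\begin{theorem}\label{lattice}
The maps $\cI\mapsto V(\cI)$ and $N\mapsto\langle N\rangle$ are mutually inverse isomorphisms between the lattice of $2$-ideals of $\cU$ containing $\cJ^\circ$ and the lattice of submodules of $V$ containing $A_\mu$ for all $\mu\notin X^\circ$.
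\end{theorem}

The proof needs two lemmas. Let $\cU[h]=\Bbbk[h]\otimes\cU$, where $h$ is a variable of degree one. We use the same names for the extensions of $\cJ^\circ$ and $\cJ_N$ to $\cU[h]$.

\begin{lemma}\label{climb}
For every $2$-ideal $\cI$ of $\cU[h]$ and every $N$ we have
\[
\cI\subset\langle V(\cI)\rangle+\cJ^\circ+\cJ_N.
\]
\end{lemma}

\begin{proof}
Denote the right hand side by $\cI'$, and let $\alpha\in\cI$ start at $\mu$. We show that $\alpha\in\cI'$ by descending induction on $q(\mu)$. This is clear if $q(\mu)\geq N$ or $\mu\notin X^\circ$.

Suppose that $\mu$ is conjugate to a dominant weight $\kappa$. By Lemma~\ref{strings}\eqref{st.1}, there is a word $\rH:\kappa\to\mu$ such that $\one_\mu$ is a retract of $\rH\rH^*$. So $\alpha$ lies in the $2$-ideal generated by $\alpha\circ_0\id_{\rH}\in\cI$, which starts at $\kappa$. As $q(\kappa)=q(\mu)$, we may assume that $\mu=\kappa$. By (U1) and (U2) we may further assume that $\alpha$ has the form
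\[
\alpha:\one_\kappa\to\F_{\bi}\E_{\bj}\one_\kappa.
\]
If this word is empty, then $\alpha\in V(\cI)$. Otherwise $\bj$ is non-empty, since $\bi$ and $\bj$ have the same content, and the word ends with some $\E_j\one_\kappa$. Bend this last strand down to the right. The result starts at $\kappa+\alpha_j$, and $q(\kappa+\alpha_j)>q(\kappa)$ by \eqref{q}. By induction it lies in $\cI'$, and hence so does $\alpha$.

If $\mu$ is conjugate to an antidominant weight, argue in the same way with the words $\E_{\bj}\F_{\bi}$.
\end{proof}

\begin{lemma}\label{separated}
Let $\G$ and $\rH$ be $1$-morphisms of $\cU$ and let $D\in\mathbb{Z}$. For large $N$, the space $\cJ_N\cap\Hom(\G,\rH)$ is zero in all degrees $\leq D$.
\end{lemma}

\begin{proof}
By \eqref{energy} and Proposition~\ref{galois}, $V(\cJ_N)$ is spanned by elements of energy at least $N$. So the $2$-ideal $\bigcap_N\cJ_N$ contains no non-zero bubble. It is zero by Proposition~\ref{detect} for $K=Z$. The claim follows because the $\cJ_N$ decrease and $\Hom(\G,\rH)$ is finite dimensional in degrees $\leq D$.
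\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}]
In view of Proposition~\ref{galois}, it remains to prove that $\cI=\langle V(\cI)\rangle$ whenever $\cJ^\circ\subset\cI$. Let $\alpha\in\cI$, and write $\alpha=\sum_{d\leq D}\alpha_d$ with $\alpha_d$ of degree $d$. The element $\tilde\alpha=\sum_dh^{D-d}\alpha_d$ of $\cU[h]$ is homogeneous of degree $D$, so it generates a graded $2$-ideal $\tilde\cI$. By Lemma~\ref{climb},
\[
\tilde\alpha\in\langle V(\tilde\cI)\rangle+\cJ^\circ+\cJ_N
\]
for all $N$. The three summands are graded, so we may take components of degree $D$. By Lemma~\ref{separated}, the last summand contributes nothing for large $N$. Setting $h=1$ maps $V(\tilde\cI)$ into $V(\cI)$. We obtain $\alpha\in\langle V(\cI)\rangle+\cJ^\circ=\langle V(\cI)\rangle$.
\end{proof}

\subsection{Level one modules}\label{s5.2}

Let $\g$ be of type $ADE$, with Cartan subalgebra $\mathfrak{h}$, and let $\Bbbk$ have characteristic zero. By the theorem of Frenkel--Kac and Segal \cite{FK,Se}, the space
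\[
L_X=\bigoplus_{\lambda\in X}\mathrm{Sym}\big(t^{-1}\mathfrak{h}[t^{-1}]\big)\otimes e^\lambda
\]
is an irreducible integrable $\hat\g$-module of level one. Write $p_{i,r}=\alpha_i^\vee\otimes t^{-r}$. Let $e_j^+$ and $e_j^-$ be the Chevalley generators of $\g$. Up to a sign depending on $j$ and $\mu$, the series $\sum_m(e_j^\pm\otimes t^m)z^{-m-1}$ sends $f(p_{i,r})\otimes e^\mu$ to
\begin{equation}\label{vertex}
z^{\pm\mu_j}\exp\Big(\pm\sum_{r\geq1}\frac{p_{j,r}z^r}{r}\Big)\,f\big(p_{i,r}\mp a_{ij}z^{-r}\big)\otimes e^{\mu\pm\alpha_j}.
\end{equation}

\begin{theorem}\label{levelone}
The lattice of $2$-ideals of $\cU$ is isomorphic to the lattice of $\g[t^{-1}]$-submodules of $L_X$. The $2$-ideal $\langle\id_\lambda\rangle$ corresponds to $U(\g[t^{-1}])e^\lambda$.
\end{theorem}

\begin{proof}
For neighbors $i,j$ we have $S_{ij}(u,x)=u+(t_{ji}/t_{ij})x$. As the Dynkin diagram is a tree, there are $c_i\in\Bbbk^\times$ such that
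\[
\bar S_{ij}(u,x)=\big(1-c_jx/(c_iu)\big)^{-a_{ij}}\qquad\text{for all }i,j.
\]
Identify $V$ with $L_X$ by $\bar O_i(u)=\exp\big(-\sum_rp_{i,r}(c_iu)^{-r}/r\big)$, and put $z=(c_jx)^{-1}$. For $n=1$, the map $\psi_j^\pm$ becomes the substitution $p_{i,r}\mapsto p_{i,r}\mp a_{ij}z^{-r}$, and $\bar O_j(x)^{\mp1}$ becomes the exponential in \eqref{vertex}.

Let $f\in A_\mu$ and $\lambda=\mu\pm\alpha_j$, so that $\pm\lambda_j=\pm\mu_j+2$. Then \eqref{circle} shows that $C^\pm_{j,x^k}(f)$ is a non-zero multiple of the coefficient of $z^{k-1}$ in \eqref{vertex}. Thus, on each weight space, $C^\pm_{j,x^k}$ is proportional to $e_j^\pm\otimes t^{-k}$. Multiplication by $p_{i,r}$ is the action of $\alpha_i^\vee\otimes t^{-r}$. These elements generate $\g[t^{-1}]$, and every $\g[t^{-1}]$-submodule is the sum of its $\mathfrak{h}$-weight spaces. By Lemma~\ref{closure}, the submodules of $V$ are therefore exactly the $\g[t^{-1}]$-submodules of $L_X$. Now apply Theorem~\ref{lattice}.
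\end{proof}

This proves Theorem~\ref{main}\eqref{main.c}. The modules $U(\g[t^{-1}])e^\lambda$ are the $\g$-stable thick Demazure modules, studied in \cite{KaL}.

\section{Annihilators of simple $2$-representations}\label{s6}

\subsection{The $2$-ideal of a point}\label{s6.1}

A \emph{point} of weight $\lambda$ is a $\Bbbk$-algebra homomorphism $\pi$ from $A_\lambda$ to a field $K$. We identify it with the tuple of series $\pi_i=\pi(O_i^\lambda)$. Let $\cP_\pi$ be the sum of all $2$-ideals $\cI$ with $\cI\cap A_\lambda\subset\ker\pi$. It is the largest $2$-ideal with this property. This adapts the construction of $\mathcal{J}$-simple quotients in \cite[Subsection~6.2]{MM1}.

\begin{lemma}\label{primitive}
The $2$-ideal $\cP_\pi$ is the annihilator of a simple $2$-representation. The annihilator of any simple $2$-representation is prime.
\end{lemma}

\begin{proof}
In the $2$-representation $K\otimes_{A_\lambda}\cU(\lambda,{}_-)$, the generator $\one_\lambda$ has endomorphism algebra $K$. So there is a largest stable ideal not containing $\id_\lambda$, and the quotient by it is simple. The annihilator of the quotient meets $A_\lambda$ in $\ker\pi$, so it lies in $\cP_\pi$. Conversely, the elements of $\cP_\pi$ starting at $\lambda$ span a stable ideal that does not contain $\id_\lambda$. Hence $\cP_\pi$ acts as zero.

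Now let $\mathbf{M}$ be simple, and suppose that $\cI\cJ$ annihilates $\mathbf{M}$ while $\cJ$ does not. The components $\mathbf{M}(\beta)_m$, for $\beta\in\cJ$, generate a non-zero stable ideal. So each identity morphism is a sum of morphisms that factor through such components. For $\alpha\in\cI$, naturality then expresses each component of $\mathbf{M}(\alpha)$ through the maps $\mathbf{M}(\alpha\circ_0\beta)_m=0$. Thus $\cI$ annihilates $\mathbf{M}$.
\end{proof}

\subsection{Highest weights}\label{s6.2}

A \emph{highest weight} of a $2$-ideal $\cI$ is a dominant $\kappa\in\supp\cI$ such that $\kappa+\alpha_i\notin\supp\cI$ for all $i$. For such $\kappa$, (U4) shows that $\cI$ contains the kernel of $A_\kappa\to Z_\kappa$, and (U2) shows that
\begin{equation}\label{top}
\text{modulo $\cI$, every $1$-morphism $\kappa\to\kappa$ is a retract of some $\one_\kappa^{\oplus m}$.}
\end{equation}

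\begin{lemma}\label{cyclotomic}
If $\pi$ is a point of $Z_\kappa$, then $\cP_\pi$ is the annihilator of $\mathbf{M}(\pi)$. In particular, $\cP_\pi\cap A_\kappa=\ker\pi$, and $\kappa$ is the largest element of $\supp\cP_\pi$.
\end{lemma}

\begin{proof}
The annihilator meets $A_\kappa$ in $\ker\pi$, so it lies in $\cP_\pi$. Suppose that some element of $\cP_\pi$ acts non-trivially on some $\F_{\bi}v$. By adjunction, some $\alpha:\one_\kappa\to\G$ in $\cP_\pi$ acts non-trivially on $v$. Apply \eqref{top} to the annihilator. It follows that a component $\one_\kappa\to\one_\kappa$ of $\alpha$ acts non-trivially on $v$. This contradicts $\cP_\pi\cap A_\kappa\subset\ker\pi$.
\end{proof}

\begin{lemma}\label{highest}
Let $\cI$ be a $2$-ideal with $\varnothing\neq\supp\cI\neq X$. In finite type, $\supp\cI$ is finite. In finite type, and in affine type at positive level, $\cI$ has a highest weight.
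\end{lemma}

\begin{proof}
In both cases every weight of $X$ is conjugate to a dominant one. By Lemma~\ref{strings}\eqref{st.2} there is a dominant $\mu\notin\supp\cI$. Let $\kappa\in\supp\cI$ be dominant, and put $\pi_i=u^{\kappa_i}$. The $2$-ideal $\langle\id_\mu\rangle\subset\cI$ is graded and does not contain $\id_\kappa$. So it meets $A_\kappa$ in positive degrees only, and hence lies in $\cP_\pi$. By Lemma~\ref{cyclotomic} and (U5), $\mu$ is not a weight of the irreducible module of highest weight $\kappa$. By \cite[Propositions~11.2 and 12.5]{Kac}, this means that $\mu\not\leq\kappa$.

In finite type, only finitely many dominant $\kappa\in X$ satisfy $\mu\not\leq\kappa$. In affine type at positive level, the dominant weights of $X$ form finitely many classes modulo the null root $\delta$, and $\mu\leq\kappa+n\delta$ for large $n$. So in both cases the set of dominant elements of $\supp\cI$ has a maximal element $\kappa$. If $\kappa+\alpha_i$ belonged to $\supp\cI$, its dominant conjugate would be a larger one.
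\end{proof}

\subsection{Prime $2$-ideals}\label{s6.3}

For dominant $\kappa$ and $\p\in\Spec Z_\kappa$ put $\cP(\kappa,\p)=\cP_\pi$, where $\pi$ is the map $A_\kappa\to\Frac(Z_\kappa/\p)$. The next theorem and Lemma~\ref{primitive} prove Theorem~\ref{main}\eqref{main.d}.

\begin{theorem}\label{primes}
\begin{enumerate}[(i)]
\item\label{pr.1} The map $\p\mapsto\p\cU$ is a bijection from $\Spec Z$ to the set of prime $2$-ideals with support $X$. Each of them has the form $\cP_\pi$.
\item\label{pr.2} The map $(\kappa,\p)\mapsto\cP(\kappa,\p)$ is a bijection from $\bigsqcup_\kappa\Spec Z_\kappa$ to the set of prime $2$-ideals that have a highest weight.
\item\label{pr.3} In finite type, and in affine type at positive level, there are no other prime $2$-ideals.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\p\in\Spec Z$ and $K=Z/\p$, so that $\cU/\p\cU=\cU_K$. By Lemma~\ref{domain}\eqref{do.1}, $\p\cU$ has support $X$ and meets $Z$ in $\p$. By Proposition~\ref{detect} it equals $\cP_\pi$ for the point $\pi:A_\lambda\to\Frac(A_K)$, so it is prime.

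Conversely, let $\cP$ be prime. Then $\p=\{z\in Z:z\cU\subset\cP\}$ is a prime ideal of $Z$. If $\cP\neq\p\cU$, then Theorem~\ref{identity} gives $z\in Z\setminus\p$ and $\mu\in X$ with $z\,\id_\mu\in\cP$. Thus $(z\cU)\langle\id_\mu\rangle\subset\cP$, and so $\id_\mu\in\cP$. This proves \eqref{pr.1}.

By Lemmas~\ref{primitive} and \ref{cyclotomic}, $\cP(\kappa,\p)$ is prime, has highest weight $\kappa$, and determines the pair $(\kappa,\p)$. Now let $\cP$ be any prime $2$-ideal with a highest weight $\kappa$. Let $f,g\in A_\kappa$ satisfy $fg\in\cP$. The product $\langle f\rangle\langle g\rangle$ is generated by the elements $f\circ_0\id_{\G}\circ_0g$ with $\G:\kappa\to\kappa$, and these lie in $\cP$ by \eqref{top}. Hence $f\in\cP$ or $g\in\cP$. So $\cP\cap A_\kappa$ is the preimage of some $\p\in\Spec Z_\kappa$.

Put $\cP'=\cP(\kappa,\p)$. Then $\cP\subset\cP'$, and both have the same intersection with $A_\kappa$. By \eqref{top}, every element of $\cP'$ between $1$-morphisms $\kappa\to\kappa$ lies in $\cP$. This says that
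\[
\langle\id_\kappa\rangle\,\cP'\,\langle\id_\kappa\rangle\subset\cP.
\]
As $\cP$ is prime and $\id_\kappa\notin\cP$, we get $\cP'=\cP$. This proves \eqref{pr.2}. Claim~\eqref{pr.3} follows from Lemma~\ref{highest}.
\end{proof}

\begin{corollary}\label{noeth}
Let $\g$ be of finite type and let $Z=\Bbbk$. Then every non-zero $2$-ideal has finite support, and intersections of prime $2$-ideals satisfy the ascending chain condition.
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{identity} and Lemma~\ref{highest}. So the primes containing a non-zero $\cI$ have the form $\cP(\kappa,\p)$, with $\kappa$ in a finite set that can only shrink as $\cI$ grows. We have $\cI\subset\cP(\kappa,\p)$ if and only if the image of $\cI\cap A_\kappa$ in $Z_\kappa$ lies in $\p$. The second claim follows because each $Z_\kappa$ is Noetherian.
\end{proof}

\subsection{Inclusions}\label{s6.4}

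For a $\Bbbk$-valued point $\xi$ of weight $\lambda$ and for $y\in\Bbbk$, let $\xi S_j(y)$ be the point of weight $\lambda-\alpha_j$ with series $\xi_i(u)S_{ij}(u,y)$.

\begin{theorem}\label{inclusions}
Let $\g$ be of finite type, and let $\pi$ and $\pi'$ be $\Bbbk$-valued points of $Z_\kappa$ and $Z_{\kappa'}$. Then $\cP_\pi\subset\cP_{\pi'}$ if and only if
\[
\pi'=\pi S_{j_1}(y_1)\cdots S_{j_n}(y_n)
\]
for some $n\geq0$, $j_a\in I$ and $y_a\in\Bbbk$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set of $\Bbbk$-valued points, of any weight, that vanish on $V(\cP_\pi)$. By definition, $\cP_\pi\subset\cP_{\pi'}$ if and only if $\pi'\in\Sigma$.

Let $D_{\bj}$ be the finite dimensional commutative algebra generated by the dots on $\F_{\bj}v$ in $\mathbf{M}(\pi)$. By Lemma~\ref{cyclotomic} and (U4), $A_{\kappa'}/(\cP_\pi\cap A_{\kappa'})$ embeds in the product of the $D_{\bj}$ over all $\bj$ of content $\kappa-\kappa'$. If $\pi'\in\Sigma$, then $\pi'$ extends to a character of some $D_{\bj}$. By (U4) it has the stated form, the $y_a$ being the values of the dots.

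For the converse, we first show that if $\xi\in\Sigma$ has weight $\lambda$ and $\xi_j$ is a rational function vanishing at $y$, then $\xi S_j(y)\in\Sigma$. Let $f\in\cP_\pi\cap A_{\lambda-\alpha_j}$, and let $g(x)\in\Bbbk[x]$ be the value of $f$ at $\xi S_j(x)$. We have
\[
\Res x^kg(x)\xi_j(x)^{-1}=\xi\big(C^+_{j,x^k}(f)\big)=0\qquad\text{for all }k\geq0.
\]
So $g/\xi_j$ is a polynomial, and $g(y)=0$, as claimed.

Now suppose that $\pi'=\xi S_{j_1}(y_1)\cdots S_{j_n}(y_n)$ with $\xi\in\Sigma$. We show that $\pi'\in\Sigma$ by induction on $n$. Let $n\geq1$. If $\xi_{j_a}$ vanishes at $y_a$ for some $a$, replace $\xi$ by $\xi S_{j_a}(y_a)$ and use induction. Otherwise consider $\pi'_i/\xi_i=\prod_aS_{ij_a}(u,y_a)$. Its only possible poles are the $y_a$ with $j_a=i$, and there $\pi'_i$ is regular and $\xi_i$ does not vanish. So it is a polynomial, and its degree $-\sum_aa_{ij_a}$ is non-negative for every $i$. Then $-\sum_a\alpha_{j_a}$ is dominant, which is impossible in finite type. Taking $\xi=\pi$ completes the proof.
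\end{proof}

For simply laced $\g$ and $Q_{ij}=\pm(u-v)^{-a_{ij}}$, the orders of vanishing of the $\pi_i$ at $y\in\Bbbk$ define a dominant weight $\kappa(y)$. Theorem~\ref{inclusions} then says that $\cP_\pi\subset\cP_{\pi'}$ if and only if $\kappa'(y)\leq\kappa(y)$ for all $y$.

\section{Further examples}\label{s7}

\subsection{Categorified $\mathfrak{sl}_2$}\label{s7.1}

Let $\g=\mathfrak{sl}_2$ and let $\Bbbk$ have characteristic zero. The non-zero prime $2$-ideals are indexed by the irreducible closed subvarieties of the spaces of monic polynomials of degree $n$, for $0\leq n\in X$. For single polynomials, $\cP_\pi\subset\cP_{\pi'}$ if and only if $\pi/\pi'$ is the square of a polynomial. The inclusion $\cP_{u^n}\subset\cP_{u^{n-2}}$ is the counterpart of the recursion for the $2$-categories $\mathscr{B}_n$ in \cite[Subsection~7.1]{MM1}.

The ascending chain condition in Corollary~\ref{noeth} does not extend to all $2$-ideals.

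\begin{proposition}\label{noacc}
For $X=2\mathbb{Z}$, the poset of subspaces of $\Bbbk[b]$ embeds in the poset of $2$-ideals of $\cU$.
\end{proposition}

\begin{proof}
Put $R=\Bbbk[a,b]$ and $\varepsilon=a-b$, and let $\partial$ be the divided difference operator on $R$. Define $\theta_\lambda:A_\lambda\to R$, for $\lambda=2,0,-2$, by sending $O^\lambda(u)$ to
\[
(u-a)(u-b),\qquad\frac{u-a}{u-b},\qquad\frac1{(u-a)(u-b)},
\]
respectively. The image of $\theta_0$ is $\Bbbk+\varepsilon R$. For a subspace $Y\subset\Bbbk[b]$ put
\[
N_{\pm2}=\theta_{\pm2}^{-1}(\varepsilon^2R),\qquad N_0=\theta_0^{-1}(\varepsilon^2Y+\varepsilon^3R),\qquad N_\lambda=A_\lambda\ \ (|\lambda|\geq4).
\]
These are ideals, and $N_0$ determines $Y$.

Evaluate the residues \eqref{circle} for $n=1$ and $p=x^k$. The operators from weight $\pm4$ to weight $\pm2$ are killed by $\theta_{\pm2}$. For an operator $C$ from weight $\pm2$ to weight $0$, the element $\theta_0C(f)$ is $\varepsilon y^k\theta_{\pm2}(f)$ up to sign, where $y\in\{a,b\}$. For an operator $C$ from weight $0$ to weight $\pm2$, the element $\theta_{\pm2}C(f)$ is $\partial(y^k\theta_0(f))$ up to sign. As $\partial$ commutes with multiplication by $\varepsilon^2$, all these operators preserve $\bigoplus_\lambda N_\lambda$. By Lemma~\ref{closure} this space is a submodule, and Proposition~\ref{galois} applies.
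\end{proof}

\subsection{Simple central reductions}\label{s7.2}

Let $C$ be symmetric and affine, let $Q_{ij}=\pm(u-v)^{-a_{ij}}$, and let $X$ have positive level. Write $\delta=\sum_in_i\alpha_i$. Since $\sum_in_ia_{ij}=0$, the series $\chi(u)=\prod_iO_i^\lambda(u)^{n_i}$ has coefficients in $Z$.

\begin{proposition}\label{simple}
Let $K=\Bbbk$, and suppose that the image of $\chi(u)$ under the central character $Z\to K$ is not a polynomial. Then $\cU_K$ has no non-zero proper $2$-ideal.
\end{proposition}

\begin{proof}
By Theorem~\ref{identity} and Lemma~\ref{highest}, the preimage $\cI$ in $\cU$ of such a $2$-ideal has a highest weight $\kappa$. Modulo $\cI$, all $O_i^\kappa(u)$ are polynomials, and hence so is $\chi(u)$. But some negative power of $u$ in $\chi(u)$ has a coefficient that is a non-zero scalar modulo $\cI$. Thus $\id_\kappa\in\cI$, a contradiction.
\end{proof}

\subsection{Weights outside the Tits cone}\label{s7.3}

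Theorems~\ref{identity}, \ref{lattice} and \ref{primes}\eqref{pr.1},\eqref{pr.2} hold in every symmetrizable type. In affine type at level zero and in indefinite type, however, Theorem~\ref{lattice} covers only the $2$-ideals that contain $\cJ^\circ$. The proof of Lemma~\ref{climb} needs a dominant or antidominant conjugate of each weight, and we do not classify the remaining $2$-ideals in these cases.

\end{document}
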